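\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\fg}{{\mathfrak g}}\nc{\fb}{{\mathfrak b}}\nc{\fn}{{\mathfrak n}}
\nc{\fp}{{\mathfrak p}}\nc{\ft}{{\mathfrak t}}\nc{\fS}{{\mathfrak S}}
\nc{\tg}{{\tilde{\mathfrak g}}}
\nc{\ZZ}{{\mathbb Z}}\nc{\QQ}{{\mathbb Q}}\nc{\CC}{{\mathbb C}}
\nc{\FF}{{\mathbb F}}\nc{\HH}{{\mathbb H}}
\nc{\cA}{{\mathcal A}}\nc{\cB}{{\mathcal B}}\nc{\cC}{{\mathcal C}}
\nc{\cD}{{\mathcal D}}\nc{\cE}{{\mathcal E}}\nc{\cF}{{\mathcal F}}
\nc{\cH}{{\mathcal H}}\nc{\cL}{{\mathcal L}}\nc{\cN}{{\mathcal N}}
\nc{\cO}{{\mathcal O}}\nc{\cP}{{\mathcal P}}\nc{\cR}{{\mathcal R}}
\nc{\cT}{{\mathcal T}}\nc{\cW}{{\mathcal W}}
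\nc{\bI}{{\mathbf I}}\nc{\bK}{{\mathbf K}}\nc{\bP}{{\mathbf P}}
\nc{\sH}{{\mathsf H}}\nc{\sN}{{\mathsf N}}\nc{\sS}{{\mathsf S}}
\nc{\al}{\alpha}\nc{\ga}{\gamma}\nc{\la}{\lambda}\nc{\La}{\Lambda}
\nc{\Gr}{\on{Gr}}\nc{\Hom}{\on{Hom}}\nc{\Ext}{\on{Ext}}\nc{\End}{\on{End}}
\nc{\Ind}{\on{Ind}}\nc{\Sym}{\on{Sym}}\nc{\Spec}{\on{Spec}}
\nc{\Rep}{\on{Rep}}\nc{\CT}{\on{CT}}\nc{\St}{\on{St}}

\title[Derived Satake over integers]{The derived geometrical Satake correspondence over integers and at small primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G^\vee$ be a complex reductive group with connected center, and $G$ its Langlands dual over $\ZZ$. With no prime inverted, we construct a functor from the equivariant derived category of the affine Grassmannian of $G^\vee$ to $G$-equivariant coherent sheaves on $\fg^*$. It lifts equivariant cohomology, and it sends the costandard complexes to direct images of line bundles on partial Grothendieck alterations. For $G^\vee$ simple and adjoint, the derived Satake equivalence holds monoidally once the primes that are not very good are inverted. Each of these primes must be inverted, except possibly $3$ in type $G_2$.
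\end{abstract}
\maketitle

\section*{Introduction}
Let $G^\vee$ be a complex reductive group with affine Grassmannian $\Gr$. Let $G$ be the dual group over $\ZZ$ and $\fg$ its Lie algebra. Equivariant perverse sheaves on $\Gr$ are described over $\ZZ$ by the geometrical Satake correspondence \cite{MV}. For coefficients in a field of characteristic zero, the whole derived category is described by an equivalence (cf. \cite{ABG,BF})
\begin{equation}\label{derived}
D_{G^\vee(\cO)}(\Gr)\cong D^G_{perf}(\Sym(\fg[-2])).
\end{equation}
Zhu \cite{Z} proposed that \eqref{derived}, or at least a functor $DS$ from left to right lifting equivariant cohomology, should exist over the integers after inverting some small primes. His main theorem is evidence for this. It assumes $G^\vee$ simple and adjoint and inverts the primes that are not very good. It then identifies the equivariant cohomology of the standard and costandard complexes, as modules over the regular centralizer, with the modules attached to certain coherent sheaves.

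The closest later results are the following. Riche \cite{Ri} proved an analogue of \eqref{derived} in very good characteristic, in which the left side is replaced by the homotopy category of parity complexes. Achar--Rider \cite{AR} and Mautner--Riche \cite{MR} determined the stalks of standard perverse sheaves in good characteristic. Devalapurkar \cite{De} studied the restriction to the regular locus with general coefficients. In bad characteristic the parity vanishing on which \cite{AR,MR} rest is false \cite{Ju}, and even the stable limit of these stalks is left open in \cite{ADR}.

In this note we construct $DS$ over $\ZZ$, and we prove Zhu's theorem over $\ZZ$ at the level of coherent sheaves. We then prove \eqref{derived} itself over Zhu's ring of coefficients. Finally we show that for a monoidal equivalence this ring cannot be made smaller, apart from one prime in type $G_2$ that we cannot decide.

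\section{Main results and notations}
\subsection{}
Throughout, $G^\vee$ is connected reductive with connected center, so that the derived group of $G$ is simply connected. Put $\cO=\CC[[t]]$, $F=\CC(\!(t)\!)$, $\bK=G^\vee(\cO)$ and $\Gr=G^\vee(F)/\bK$. Fix $T^\vee\subset B^\vee\subset G^\vee$ and the dual torus $T\subset G$. Let $X=X^*(T)$, with dominant cone $X^+$.

Let $D_\bK$ be the bounded constructible $\bK$-equivariant derived category of $\Gr$, with coefficients in $\ZZ$ unless otherwise stated. Its unit for the convolution $*$ is $\delta$. Let $\Rep(G)$ be the category of representations on free modules of finite rank, and $V\mapsto\cP(V)$ the Satake functor. For $\la\in X^+$, the $!$- and $*$-extensions of $\ZZ[\dim\Gr^\la]$ from the orbit $\Gr^\la$ fit into a sequence
\begin{equation}\label{seq}
i^\la_!\to I^\la_!\to I^\la_*\to i^\la_*.
\end{equation}
Here $I_!^\la=\cP(W^\la)$ and $I_*^\la=\cP(S^\la)$, where $W^\la$ and $S^\la$ are the Weyl and Schur modules.

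Let $\cR=\cP(\cO_G)$ be the regular sheaf, an ind-object. As in \cite{ABG}, put
\[
DS(\cF)=\bigoplus_n\Hom_{D_\bK}(\delta,\cF*\cR[n]).
\]
This is a graded $G$-equivariant module over the ring $DS(\delta)$.

\subsection{}
Let $B=TU\subset G$ be the \emph{negative} Borel subgroup, $\fn=\on{Lie}U$ and $\cB=G/B$. Let $P_\la\supset B$ be the parabolic subgroup attached to $\la$, and $\fn_\la$ the Lie algebra of its unipotent radical. Over $\ZZ$ one has to use $\fg^*$ rather than $\fg$, so we define the partial Grothendieck alteration as
\[
\tg_\la=G\times^{P_\la}\fn_\la^\perp\subset G/P_\la\times\fg^*,\qquad \tg=G\times^B\fn^\perp .
\]
We normalize $\cO(\la)$ by $\Gamma(G/P_\la,\cO(\la))=S^\la$; this differs from \cite{Z} by $\la\mapsto-w_0\la$.

Regard $\ft^*$ as the space of linear forms on $\fg$ that vanish on the root spaces. Let $\psi\in\fg^*$ take the value $1$ on a suitable generator of each simple root space, and vanish on the other weight spaces. Define
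\[
\kappa:\ft^*\to\fg^*,\quad h\mapsto\psi+h,
\]
and let $J\subset B\times\ft^*$ be the stabilizer of $\kappa$. The pullback by $\kappa$ of a $G$-equivariant sheaf is a $J$-module. We identify $R_T=\Sym\ft=\cO_{\ft^*}$ with $H^*(BT^\vee)$, and write $\HH(\cF)=H^*_{T^\vee}(\Gr,\cF)$.

\begin{thm}\label{Main1}
The following hold over $\ZZ$.
\begin{enumerate}
\item[(i)] $DS(\delta)\cong\Sym\fg$ as $G$-equivariant graded rings, with $\fg$ in degree $2$, and $DS(\cP(V))\cong V\otimes\Sym\fg$. Thus $DS$ is a cohomological functor from $D_\bK$ to graded $G$-equivariant coherent sheaves on $\fg^*$.
\item[(ii)] $DS$ takes $I^\la_!\to I^\la_*\to i^\la_*$ to
\[
W^\la\otimes\Sym\fg\to S^\la\otimes\Sym\fg\to\Gamma(\tg_\la,\cO(\la)),
\]
where the second map is restriction from $G/P_\la\times\fg^*$.
\item[(iii)] $\Spec H_*^{T^\vee}(\Gr)\cong J$, and there is an isomorphism of $J$-modules $\kappa^*DS(\cF)\cong\HH(\cF)$, natural in $\cF\in D_\bK$.
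\end{enumerate}
\end{thm}

Let $\cL^\la_*=\kappa^*\Gamma(\tg_\la,\cO(\la))$, and let $\cL^\la_!$ be the dual of $\cL_*^{-w_0\la}$.

\begin{cor}\label{Cor}
Over $\ZZ$, the functor $\HH$ takes \eqref{seq} to the sequence of $J$-modules
\[
\cL^\la_!\to W^\la\otimes R_T\to S^\la\otimes R_T\to\cL^\la_*.
\]
The map $H^*(\Gr,I^\la_*)\to H^*(\Gr,i_*^\la)$ is the restriction of sections of $\cO(\la)$ from $G/P_\la$ to the fiber of $\tg_\la$ over $\psi$.
\end{cor}

These are \cite[Theorem 1.1, Corollary 1.2]{Z} with no prime inverted. At torsion primes one must use $T^\vee$ in place of $\bK$, see Remark \ref{Kequiv}. The first assertion of (iii) is proved in \cite{YZ} after inverting some primes.

\subsection{}
Let $\La$ be a subring of $\QQ$ or a field, and regard $D_\bK(\La)$ as a stable $\infty$-category. For a $G$-equivariant algebra $\cA$, let $D^G_{perf}(\cA)$ be the thick subcategory of equivariant $\cA$-modules generated by the $V\otimes\cA$. For $G^\vee$ simple, let $S$ consist of the bad primes and, in type $A_n$, the primes dividing $n+1$. This is the set inverted in \cite{Z}.

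\begin{thm}\label{Main2}
\begin{enumerate}
\item[(i)] There is a $G$-equivariant $E_2$-algebra $\cA$ with $H^*(\cA)=\Sym\fg$ and a monoidal equivalence $D_\bK(\La)\cong D^G_{perf}(\cA)$. It takes $\cP(V)$ to $V\otimes\cA$ and induces $DS$ on cohomology.
\item[(ii)] Suppose that $G^\vee$ is simple and adjoint and $S\subset\La^\times$, or that $G^\vee=GL_n$. Then $\cA$ is formal, so that \eqref{derived} holds over $\La$ as a monoidal equivalence.
\item[(iii)] Suppose that $G^\vee$ is simple and adjoint, and that some $p\in S$ with $(G^\vee,p)\ne(G_2,3)$ is not invertible in $\La$. Then there is no $\La$-linear monoidal equivalence \eqref{derived}.
\end{enumerate}
\end{thm}

We do not know what happens for $(G_2,3)$. Part (iii) concerns monoidal equivalences; for plain triangulated ones we only have the counterexample of Remark \ref{spin}.

\subsection{}
The proof in \cite{Z} rests on the surjectivity of the restriction map in Theorem \ref{Main1}(ii). This can fail at bad primes (Remark \ref{notsurj}). We replace it by a parity theorem for $\cR$ (Proposition \ref{stable}) and by the following statement.

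\begin{thm}\label{Main3}
Over $\ZZ$ and over every field, for $\la\in X^+$ and $i>0$,
\[
H^i(T^*\cB,\cO(\la))=H^i(\tg,\cO(\la))=0.
\]
\end{thm}

This is due to Broer \cite{Br} in characteristic zero and to Kumar--Lauritzen--Thomsen \cite{KLT} in good characteristic. Our proof does not use a Frobenius splitting.

\subsection{Plan of the paper}
Theorem \ref{Main3} is proved in \S\ref{S2}, Theorem \ref{Main1} and its corollary in \S\ref{S3}, and Theorem \ref{Main2} in \S\ref{S4}.

\subsection{Further conventions and notations}
We put $\ell=\dim\cB$ and $r=\dim T$. We write $Q^+$ for the monoid generated by the positive roots of $G$, and $d_\mu=\langle\mu,2\rho^\vee\rangle$. A weight also denotes the corresponding character of $B$. A subgroup is \emph{saturated} if the quotient is torsion free. We apply \cite{MV,YZ,GR} to the Borel subgroup opposite to $B^\vee$, which is the one dual to $B$.

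\section{Proof of Theorem \ref{Main3}}\label{S2}
The second vanishing follows from the first, since $\Sym(\fg/\fn)$ has a $B$-stable filtration with associated graded $\Sym\ft\otimes\Sym(\fg/\fb)$. By semicontinuity and base change it suffices to work over an algebraically closed field $k$ of characteristic $p>0$.

\subsection{The moment map}
\begin{lem}\label{moment}
\begin{enumerate}
\item[(i)] The action map $U\times\ft^*\to\fn^\perp$ is dominant, and $\tg\to\fg^*$ is generically \'etale.
\item[(ii)] The image of $T^*\cB\to\fg^*$ has dimension $2\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
At a point $h\in\ft^*$, both differentials in (i) have determinant $\pm\prod_{\al>0}h(\al^\vee)$. The coroots are nonzero in $\ft$, because the derived group is simply connected. This proves (i).

It follows that $Y=\Spec\Gamma(\tg,\cO)$ is irreducible of dimension $2\ell+r$ and finite over $\fg^*$, and that $\tg\to Y$ is onto. The zero fiber of $Y\to\ft^*$ has dimension at least $2\ell$, and its preimage in $\tg$ is $T^*\cB$. This proves (ii).
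\end{proof}

\subsection{An inequality}
We may now assume that $G$ is semisimple. Let $\cT$ be the tangent sheaf of $\cB$, and put
\[
h^i_\la(n)=\sum_{j\le n}\dim H^i(\cB,\Sym^j\cT\otimes\cO(\la)).
\]
The next argument is modeled on the Andersen--Haboush proof of Kempf's theorem. It uses the special role of the weight $-\rho$ observed in \cite{BMR}.

\begin{prop}\label{ineq}
There is a constant $c$ such that $p^{2\ell}\,h^i_\la(n)\le h^i_{p\la}(pn+c)$ for all $i,n$ and $\la$.
\end{prop}
\begin{proof}
Let $\cL=\cO((p-1)\rho)$, and let $\cD$ be the sheaf of crystalline differential operators on $\cL$. Its order filtration $\cD_{\le n}$ has associated graded $\Sym\cT$. Let $Fr:\cB\to\cB'$ be the relative Frobenius. We use two known facts.
\begin{itemize}
\item The $p$-curvature makes $Fr_*\cD$ a vector bundle $\cE$ of rank $p^{2\ell}$ on $T^*\cB'$, whose restriction to the zero section is $\mathcal End(Fr_*\cL)$. It maps $\Sym^n\cT_{\cB'}$ into $\cD_{\le pn}$. See \cite[\S2]{BMR}.
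\item $Fr_*\cL\cong\St\otimes\cO_{\cB'}$, and the Steinberg module $\St$ is irreducible under $\fg$. See \cite[II.3.18--19]{Ja}.
\end{itemize}
Choose $p^{2\ell}$ elements of the enveloping algebra of $\fg$ whose images form a basis of $\End(\St)$. Let $c$ bound their degrees. They define a map $\theta:\cO^{\oplus p^{2\ell}}\to\cE$ on $T^*\cB'$, which is an isomorphism along the zero section. The moment map is proper and the zero section is its fiber over $0$. Hence $\theta$ is an isomorphism over a neighborhood of $0\in\fg^{*\prime}$. Therefore
\begin{equation}\label{theta}
H^i(T^*\cB',\cO(\la))^{\oplus p^{2\ell}}\to H^i(T^*\cB',\cE(\la))=H^i(\cB,\cD\otimes\cO(p\la))
\end{equation}
becomes an isomorphism after localization at $0$. Its source is a graded module over $\Sym\fg'$, so it embeds in its localization at $0$. Thus \eqref{theta} is injective.

On the part of degree $\le n$, the map \eqref{theta} factors through $H^i(\cB,\cD_{\le pn+c}\otimes\cO(p\la))$. This space has dimension at most $h^i_{p\la}(pn+c)$.
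\end{proof}

\subsection{End of the proof}
Fix $i>0$, and take first $\la=0$. The graded $\Sym\fg$-module $H^i(T^*\cB,\cO)$ is finitely generated. By Lemma \ref{moment}(ii) the moment map is generically finite onto its image, so this module has support of dimension $e<2\ell$. If it were nonzero, we would have $h^i_0(n)\sim Cn^e$ with $C>0$. Proposition \ref{ineq} would then give $p^{2\ell}\le p^e$, which is absurd.

For general $\la\in X^+$, put $P=P_\la$ and consider the proper map $f:T^*\cB\to\tg_\la$. The sheaf $R^if_*\cO$ corresponds to the $P$-module $R^i\Ind_B^P\Sym(\fg/\fb)$. Now $\Sym(\fg/\fb)$ has a filtration with associated graded $\Sym(\fg/\fp)\otimes\Sym(\fp/\fb)$. By the tensor identity and the case $\la=0$ for the flag variety $P/B$, we get $R^if_*\cO=0$ for all $i>0$. The variety $\tg_\la$ is projective over $\fg^*$, and $\cO(\la)$ is ample on it. So $H^i(T^*\cB,\cO(p^m\la))=0$ for $m\gg0$ by Serre's theorem. Applying Proposition \ref{ineq} $m$ times gives $h^i_\la=0$. \qed

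\section{Proof of Theorem \ref{Main1}}\label{S3}
In \S\S\ref{review}--\ref{parity} the coefficient ring $\La$ is $\ZZ$, $\QQ$ or $\FF_p$.

\subsection{Review of Wakimoto sheaves and weight functors}\label{review}
Let $\bI\subset\bK$ be the Iwahori subgroup attached to $B^\vee$. Let $j_{w!},j_{w*}$ be the standard and costandard perverse sheaves on the affine flag variety. Recall from \cite{AB} the Wakimoto sheaves $\cW_\la$, $\la\in X$. They satisfy $\cW_\la*\cW_\mu\cong\cW_{\la+\mu}$ associatively, and $\cW_\la=j_{t^\la*}$ for $\la\in X^+$. For such $\la$, the complex $\nabla_\la:=\cW_\la*\delta$ is the $*$-extension of $\La[d_\la]$ from the open cell $\bI t^\la\subset\Gr^\la$. The complexes $\nabla_\la*\cP(V)$ are perverse; see \cite{Ga1} for fields, and reduce modulo primes for $\ZZ$.

For a parahoric $\bI\subset\bP\subset\bK$ and $\cF\in D_\bP$, put
\[
\sN_\bP(\cF)=\Hom^*_\bP(\delta,\cF*\cR)=\varinjlim_{(V,v)}\Hom^*_\bP(\cP(V),\cF).
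\]
The limit runs over $V\in\Rep(G)$ and $v\in V=\Hom_G(V^*,\cO_G)$. We write $[\phi,v]$ for the class of $\phi$; the map $v\mapsto[\phi,v]$ is $G$-equivariant. We have $\sN_\bK=DS$. Put $\sN=\sN_\bI$ and $\sN_\la=\sN(\cW_\la*\delta)$. The formula
\[
[\phi,v]\cdot[\phi',v']=[(\cW_\la*\phi')\circ(\phi*1),\,v\otimes v']
\]
defines a product $\sN_\la\otimes\sN(\cF)\to\sN(\cW_\la*\cF)$. With $\la=0$, the same formula makes $\sN_\bP(\cF)$ a module over $\sN_\bP(\delta)$. The tensor identity gives $\cP(V)*\cR\cong V\otimes\cR$, whence $\sN_\bP(\cP(V))=V\otimes\sN_\bP(\delta)$.

Let $U^\vee$ be the unipotent radical of $B^\vee$, and $s_\mu:\fS_\mu=U^\vee(F)t^\mu\to\Gr$ the inclusion. Put
\[
\CT_\mu(\cF)=H^{*-d_\mu}_{T^\vee}(\fS_\mu,s_\mu^!\cF),\qquad \CT=\bigoplus_\mu\CT_\mu .
\]
We use three standard properties.

(a) We have $\CT(\cP(V))=V\otimes R_T$, and naturally in $\cF\in D_\bI$,
\[
\CT(\cW_\la*\cF*\cP(V))\cong\la\otimes\CT(\cF)\otimes V,
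\]
compatibly with the monoidal structures. For the right factor this is the monoidality of the weight functors \cite{MV,YZ}. For the left factor, note that for dominant $\la$ the functor $\cW_\la*$ is translation by $t^\la$ followed by $*$-averaging along $U^\vee(\cO)$, up to the shift $[d_\la]$. The same holds without equivariance.

(b) The non-equivariant $\CT$ is conservative on $D_\bI$. Indeed, let $\Gr^\la$ be a maximal orbit meeting the support of $\cF$. For $\mu\in W\la$, the intersection of $\fS_\mu$ with the support is contained in the affine space $U^\vee(\cO)t^\mu\subset\bI t^\mu$. So $\CT_\mu$ detects the $!$-restriction of $\cF$ to $\bI t^\mu$.

(c) Let $\la\in X^+$, and let $\iota_\mu$ be the inclusion of the point $t^\mu$. By adjunction,
\[
\Hom^*_\bI(\cP(V),\nabla_\la)=\Hom^*_\bI(\cW_{-\la}*\delta,\cP(V^*))=H^{*+d_\la}_{T^\vee}(\iota_{-\la}^!\cP(V^*)).
\]
Under this identification, $\phi\mapsto\CT(\phi)\in(V_\la)^*\otimes R_T$ is the push-forward from $t^{-\la}$ to $\fS_{-\la}$. By the localization theorem, each element of its kernel is killed by a product of coroots of $G$. Such a product is nonzero in $R_T$.

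By (a), the assignment $[\phi,v]\mapsto(g\mapsto\CT(\phi)(g^{-1}v))$ is a ring homomorphism
\[
\epsilon:\bigoplus_\la\sN_\la\to\bigoplus_\la\Ind_T^G(R_T\otimes\la).
\]
By Lemma \ref{moment}(i), restriction to $G\times^T\ft^*$ embeds $\Gamma(\tg,\cO(\la))$ in $\Ind_T^G(R_T\otimes\la)$. Ginzburg and Riche \cite[\S2]{GR} prove that in characteristic zero the push-forward in (c) is injective, with the same image as $(V^*\otimes\Sym(\fg/\fn)\otimes\la)^B\to(V_\la)^*\otimes R_T$. In other words:

\begin{prop}[\cite{GR}]\label{GR}
For $\La=\QQ$ and $\la\in X^+$, the map $\epsilon$ is an isomorphism from $\sN_\la$ onto $\Gamma(\tg,\cO(\la))$.
\end{prop}

\subsection{Localization to the flag variety}
Following \cite{AB,ABG}, let $b_\mu:I^\mu_*\to\nabla_\mu$ be the restriction to the open cell. The module $\Hom(I^\la_**I^\mu_*,\nabla_{\la+\mu})$ is free of rank one, and $\CT$ is injective on it. So by (a), the product of $b_\la$ and $b_\mu$ is $b_{\la+\mu}$ composed with the multiplication $S^\la\otimes S^\mu\to S^{\la+\mu}$. Consequently, the ring $\bigoplus_{\mu\in X^+}S^\mu$ acts on the ind-perverse sheaves $\cN_\la=\nabla_\la*\cR$, $\la\in X^+$, by
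\[
S^\mu\otimes\cN_\la\cong\cW_\la*I^\mu_**\cR\xrightarrow{b_\mu}\cN_{\la+\mu}.
\]
On $\sN_\la$, an element $f\in S^\mu$ acts as multiplication by $[b_\mu,f]$.

The graded module $\bigoplus_{\la\in X^+}\sN^j_\la$ over this ring defines a $G$-equivariant quasi-coherent sheaf $\cH^j$ on $\cB$. Let $\sH^j$ be its fiber at the base point. Then $\sH=\bigoplus_j\sH^j$ is a $B$-module with a commuting action of $R_T$, and $\sH^j=0$ for $j<0$. The map $\epsilon$ induces a $B$-map
\[
\epsilon:\sH\to\Ind_T^BR_T=\cO_U\otimes R_T .
\]

\begin{lem}\label{ss}
For $\nu\in X$ and $\la\in X^+$ there are spectral sequences
\[
E_2^{ij}=H^i(\cB,\cH^j(\nu+\la))\Rightarrow\sN^{i+j}_{\nu+\la},
\]
compatible with the multiplication maps from $\la$ to $\la+\mu$ by elements of $S^\mu$.
\end{lem}
\begin{proof}
Fix a strictly dominant weight $\eta$ and a basis $f_1,\dots,f_m$ of $V=S^\eta$. The map $b_\eta$ defines a Koszul complex of perverse sheaves with terms $\nabla_{\la+i\eta}*\cP(\wedge^iV^*)$. By (a), the non-equivariant $\CT$ of each term lies in degree zero. The resulting complex is $\wedge^\bullet V^*$, with differential given by the surjection $V\to V_\eta$, and so it is exact. By (b), applied to the total object, the Koszul complex is exact.

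Convolving with $\cR$, we find that the Koszul complex $\cN_\la\to\cN_{\la+\eta}^{\oplus m}\to\cdots$ of $f_1,\dots,f_m$ is exact for all $\la\in X^+$. By the usual d\'evissage, so is that of $f_1^n,\dots,f_m^n$. In the limit over $n$ we obtain a finite \v Cech resolution
\[
0\to\cN_\la\to\bigoplus_a\cN[f_a^{-1}]_\la\to\bigoplus_{a<b}\cN[(f_af_b)^{-1}]_\la\to\cdots
\]
in the category of ind-perverse sheaves.

The functors $\Hom^j_\bI(\cW_{-\nu}*\delta,-)$ extend to a $\delta$-functor on this category that commutes with filtered limits. Their value on $\cN_\la$ is $\sN^j_{\nu+\la}$. Apply them to the resolution. The $E_1$-term of the resulting spectral sequence is the \v Cech complex of $\cH^j(\nu+\la)$ for the affine cover $\{f_a\neq0\}$ of $\cB$.
\end{proof}

\subsection{Parity}\label{parity}
The module $\sH$ is a stable limit of stalks of the $I^\la_!$, and is a form of the semi-infinite sheaf of \cite{Ga2,ADR}. We compute it by playing the positivity of its weights against a relation in semisimple rank one.

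\begin{lem}\label{weights}
The weights of $\sH$ lie in $Q^+$. The zero weight space lies in even degrees, and $\epsilon$ is injective on it. The kernel of $\epsilon$ is the $R_T$-torsion submodule of $\sH$.
\end{lem}
\begin{proof}
Each $\phi\in\Hom^j_\bI(\cP(V),\nabla_\la)$ gives a $B$-map $\bar\phi:V\otimes(-\la)\to\sH^j$. Every element of weight $\ga$ has the form $\bar\phi(v)$ with $v\in V_{\la+\ga}$.

Take $\eta$ very dominant. In the finitely many weights that matter, $W^{\la+\ga+\eta}$ is freely generated over the distribution algebra of $U$ by its highest weight vector. So there is a $B$-map $W^{\la+\ga+\eta}\to V\otimes\eta$ sending this vector to $v$. It lifts to a $G$-map to $V\otimes S^\eta$. Replace $\phi$ by $\phi\cdot b_\eta$, composed with this map. We may thus assume that $V=W^{\la+\ga}$ and that $v$ is its highest weight vector.

Now $\Hom^*_\bI(I^{\la+\ga}_!,\nabla_\la)$ vanishes unless $\ga\in Q^+$, by support. For $\ga=0$ it is $R_T$, and $\CT$ is injective on it. Since $v$ generates $V$ under $U$, we have $\epsilon(\bar\phi(v))=0$ only if $\CT(\phi)=0$. In that case $\phi$ is a torsion element by (c). Conversely, the target of $\epsilon$ is torsion free.
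\end{proof}

For each simple root $\al$, let $P_\al\supset B$ be the minimal parabolic subgroup. Fix $\omega_\al\in X^+$ with $\langle\omega_\al,\al^\vee\rangle=1$.

\begin{lem}\label{cone}
Let $M$ be a $B$-module with weights in $Q^+\smallsetminus\{0\}$. If $\Ind_B^{P_\al}(M\otimes(-\omega_\al))=0$ for all simple $\al$, then $M=0$.
\end{lem}
\begin{proof}
If $M\neq0$, it has a nonzero $B$-submodule $M'$ with a single weight $\ga$. As $\ga\in Q^+\smallsetminus\{0\}$, we have $\langle\ga,\al^\vee\rangle\ge1$ for some simple $\al$. Then $\Ind_B^{P_\al}(M'\otimes(-\omega_\al))\ne0$.
\end{proof}

\begin{lem}\label{rankone}
Fix $\al$, and write $\omega=\omega_\al$, $P=P_\al$, $s=s_\al$. Let $C$ be the ring of functions on the big cell of $G/P$. There are graded $R_T$-modules $Y_\nu$, $\nu\in X$, with $R_T$-linear exact sequences
\[
0\to C\otimes R^1\Ind_B^P(\sH^{m-1}\otimes\nu)\to Y^m_\nu\to C\otimes\Ind_B^P(\sH^m\otimes\nu)\to0,
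\]
and an $s$-semilinear isomorphism $Y^m_{-\omega}\cong Y^{m-2}_{\al-\omega}$.
\end{lem}
\begin{proof}
Choose $\mu\in X^+$ with $P_\mu=P$, and a highest weight vector $g\in S^\mu$. Put $Y_\nu=\varinjlim_n\sN_{\nu+n\mu}$, where the transition maps are multiplication by $g$. Pass to the limit in Lemma \ref{ss}. The $E_2$-term becomes the cohomology of $\cH^j(\nu)$ on $\{g\neq0\}=\Spec C\times P/B$. Since $P/B=\mathbb P^1$, this gives the exact sequences.

The weight $\omega+s\omega$ is dominant, and $t^{\omega+s\omega}=(st^\omega)^2$ with lengths adding. Also $j_{st^\omega*}=j_{s!}*\cW_\omega$. This gives the Bernstein relation
\[
\cW_{s\omega}\cong j_{s!}*\cW_\omega*j_{s!}.
\]
Let $\bP_s$ be the minimal parahoric of $s$. For $\cF\in D_{\bP_s}$ we have natural isomorphisms $j_{s*}*\cF\cong\cF[1]$ and $j_{s!}*\cF\cong\cF[-1]$. Hence convolution with $j_{s*}$ gives an $s$-semilinear isomorphism, natural in $\cF$,
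\[
\Hom_\bI^{m-2}(\cW_{s\omega}*\delta,\cF)\cong\Hom^m_\bI(\cW_\omega*\delta,\cF).
\]
The cell $\bI t^{n\mu}$ is stable under $\bP_s$, since $\langle\mu,\al^\vee\rangle=0$. So the ind-perverse sheaves $\cN_{n\mu}$, and all maps between them, are $\bP_s$-equivariant. Take $\cF=\cN_{n\mu}$ and pass to the limit, noting that $-s\omega=\al-\omega$.
\end{proof}

\begin{prop}\label{stable}
The map $\epsilon$ identifies $\sH$ with $\Sym(\fg/\fn)\subset\cO_U\otimes R_T$. For $\la\in X^+$ it identifies $\sN_\la$ with $\Gamma(\tg,\cO(\la))$.
\end{prop}
\begin{proof}
\emph{Step 1.} We show by induction on odd $m$ that
\begin{equation}\label{ind}
\sH^m=0,\qquad R^1\Ind_B^{P_\al}(\sH^{m-1}\otimes(-\omega_\al))=0\ \text{ for all }\al.
\end{equation}
This is clear for $m<0$. Assume it for $m-2$, and fix $\al$. The character $\al$ gives the globally generated bundle $\cO(2)$ on $\mathbb P^1$. Therefore $R^1\Ind_B^P(\sH^{m-3}\otimes(\al-\omega))=0$ as well. By Lemma \ref{rankone}, $Y^{m-2}_{\al-\omega}=0$, and so $Y^m_{-\omega}=0$. This gives the second part of \eqref{ind}, together with $\Ind_B^P(\sH^m\otimes(-\omega))=0$. Lemmas \ref{weights} and \ref{cone} now give $\sH^m=0$.

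\emph{Step 2.} We show that $\epsilon$ is injective. Let $M\subset\sH$ be its kernel, which is the torsion submodule. By Step 1, we have $Y_\nu=C\otimes\Ind_B^P(\sH\otimes\nu)$ for $\nu=-\omega$ and $\nu=\al-\omega$. Its torsion submodule is $C\otimes\Ind_B^P(M\otimes\nu)$. A semilinear isomorphism preserves torsion. So $M^{m-2}=0$ implies $\Ind_B^{P_\al}(M^m\otimes(-\omega_\al))=0$ for all $\al$. Then $M^m=0$ by Lemmas \ref{weights} and \ref{cone}. By induction, $M=0$.

\emph{Step 3.} By Step 1 for $\ZZ$ and for $\FF_p$, the universal coefficient sequence reduces to
\[
0\to\sH_\ZZ\xrightarrow{p}\sH_\ZZ\to\sH_{\FF_p}\to0.
\]
By Step 2, $\epsilon$ is injective modulo every prime. So $\sH_\ZZ$ is a saturated subgroup of $\cO_U\otimes R_T$. The subgroup $\Sym(\fg/\fn)$ is also saturated, by Lemma \ref{moment}(i). The two agree over $\QQ$ by Proposition \ref{GR}. Hence they are equal, and the case of $\FF_p$ follows.

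Finally, by Theorem \ref{Main3} the spectral sequence of Lemma \ref{ss} with $\nu=0$ is concentrated in the column $i=0$. This proves the second assertion.
\end{proof}

\subsection{Proof of (i) and (ii)}
We work over $\ZZ$. Put $R=\sN_0=\Gamma(\tg,\cO)$. By Lemma \ref{moment}(i), $\Sym\fg$ is a saturated subring of $R$.

For $\bI\subset\bP\subset\bK$ and $\cF\in D_\bP$, let $\pi_\bP^*:\sN_\bP(\cF)\to\sN(\cF)$ be the forgetful map. Let $\pi_{\bP*}$ be the map in the other direction given by integration over $\bP/\bI$. They satisfy the projection formula
\begin{equation}\label{proj}
\pi_{\bP*}(x\cdot\pi_\bP^*y)=\pi_{\bP*}(x)\cdot y,\qquad x\in R,\ y\in\sN_\bP(\cF).
\end{equation}
Rationally, $R_\QQ=DS(\delta)_\QQ\otimes_{R_{T,\QQ}^W}R_{T,\QQ}$. Here $\pi_\bP^*\pi_{\bP*}$ acts on the second factor as the Demazure operator $\partial_{w_\bP}$, where $w_\bP$ is the longest element for $\bP$. Taking $\bP$ minimal, we see that all the $\partial_w$ preserve $R$.

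We claim that $DS(\delta)_\QQ=\Sym\fg_\QQ$ inside $R_\QQ$. In degree two, $R_\QQ$ is the sum of $DS^2(\delta)_\QQ$ and the trivial $G$-module $\ft_\QQ$. So $DS^2(\delta)_\QQ$ contains $[\fg,\fg]_\QQ$. It also contains the center $\ft_\QQ^W$. Thus $DS(\delta)_\QQ\supset\Sym\fg_\QQ$. By Kostant's theorem $R_\QQ=\Sym\fg_\QQ\otimes_{R_{T,\QQ}^W}R_{T,\QQ}$, so the two rings have the same Hilbert series. The claim follows.

\begin{lem}\label{unit}
There is $x\in R$ of degree $2\ell$ with $\partial_{w_0}x=1$.
\end{lem}
\begin{proof}
By the claim and saturation, $\partial_{w_0}$ is a $\Sym\fg$-linear map $R\to\Sym\fg$ of degree $-2\ell$. The sheaf $\cO_\tg$ has a Koszul resolution on $\cB\times\fg^*$ with terms $\wedge^j\fn\otimes\Sym\fg$. It is generated in degrees $2j\le2\ell$. Together with Theorem \ref{Main3}, this shows that $R$ is generated over $\Sym\fg$ in degrees $\le2\ell$. So the image of $\partial_{w_0}$ is the ideal generated by an integer $c$.

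The trace of $R$ over $\Sym\fg$ is $y\mapsto\pm\partial_{w_0}(y\prod_{\al>0}\al^\vee)$, so it is divisible by $c$. For every $p$, Lemma \ref{moment}(i) shows that $R$ is finite \'etale over $\Sym\fg$ at the prime ideal $(p)$. Hence the trace is nonzero modulo $p$, and $c=\pm1$.
\end{proof}

Write $w_0=w_\bP w'$ with lengths adding. Then $x_\bP=\partial_{w'}x$ satisfies $\pi_{\bP*}x_\bP=1$ in $\sN^0_\bP(\delta)=\ZZ$. By \eqref{proj}, \emph{the map $\pi_\bP^*$ is split injective for all $\cF\in D_\bP$}.

Take $\bP=\bK$. Then $DS(\delta)$ and $\Sym\fg$ are saturated subrings of $R$ that agree rationally, so they are equal. Hence $DS(\cP(V))=V\otimes\Sym\fg$. The $\cP(V)$ generate $D_\bK$ as a triangulated category, so every $DS(\cF)$ is finitely generated. This proves (i).

Now let $\bP$ be the parahoric whose Levi factor is the centralizer $L^\vee$ of $\la$. The sheaf $\nabla_\la$ is $\bP$-equivariant. The restriction $i^\la_*\to\nabla_\la$ identifies $DS(i^\la_*)$ with $\sN_\bP(\nabla_\la)$, since both are computed by $L^\vee$-equivariant morphisms out of the stalks at $t^\la$. So $DS(i^\la_*)$ is a saturated subgroup of $\sN_\la=\Gamma(\tg,\cO(\la))$. The subgroup $\Gamma(\tg_\la,\cO(\la))$ is also saturated, because $\tg\to\tg_\la$ is dominant in every characteristic.

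Rationally, both subgroups equal $\Sym\fg\cdot S^\la$. For the first, $DS(I^\la_*)_\QQ\to DS(i^\la_*)_\QQ$ is onto by the parity vanishing of intersection cohomology in characteristic zero. For the second, this is \cite[Theorem 1.3]{Z} over $\QQ$. So the two subgroups coincide. The maps in (ii) are $\Sym\fg$-linear and are the natural ones in degree zero, which determines them. \qed

\subsection{Proof of (iii)}
We recall three facts from \cite[\S\S2--3]{YZ}.
\begin{itemize}
\item There is an isomorphism $\HH(\cP(V))\cong V\otimes R_T$, with $V_\mu$ in degree $-d_\mu$. It splits the filtration of $\HH$ by semi-infinite orbits, whose associated graded is $\CT$.
\item Fusion gives $\HH(\cF*\cP(V))\cong\HH(\cF)\otimes V$, naturally in $\cF$. The construction of \emph{loc. cit.} applies to all $\cF\in D_\bK$.
\item The coaction of $H_*^{T^\vee}(\Gr)$ on the modules $\HH(\cP(V))$ is given by a homomorphism $\sigma:\Spec H_*^{T^\vee}(\Gr)\to B\times\ft^*$.
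\end{itemize}
Define
\[
c_\cF:DS(\cF)\to\HH(\cF),\qquad[\phi,v]\mapsto\HH(\phi)(v\otimes1).
\]
Then $c_\delta:\Sym\fg\to R_T$ is a ring homomorphism, and $c_\cF$ is linear over it. By the compatibility with filtrations, $c_\delta$ kills $\fn$ and is the identity on $\ft$. It maps $\fg_\ga$ to degree $2-d_\ga$. So $c_\delta$ is given by $h\mapsto\psi'+h$, where $\psi'\in\fg^*$ is supported on the simple root spaces.

\begin{lem}\label{regular}
The form $\psi'$ takes the values $\pm1$ on generators of the simple root spaces, so we may take $\psi=\psi'$. Its orbit has dimension $2\ell$ in every characteristic.
\end{lem}
\begin{proof}
Work modulo $p$. By Theorem \ref{Main3}, a basis of $\ft$ is a regular sequence on $\sN_\la=\Gamma(\tg,\cO(\la))$, with quotient $\Gamma(T^*\cB,\cO(\la))$. By (c) and $W$-symmetry, the non-equivariant costalks of $\cR$ on the neutral component lie in even degrees. The costalk at the base point is $\Gamma(T^*\cB,\cO)$.

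Filtering $\Gr$ by $\bI$-orbits, we deduce that
\[
\Gamma(T^*\cB,\cO)=H^*(\iota_0^!\cR)\to H^*(\Gr,\cR)=\cO_G
\]
is injective. On $\Sym\fg$ this map is the pullback by $g\mapsto g\psi'$. So $G\psi'$ is dense in the image of $T^*\cB$, and has dimension $2\ell$ by Lemma \ref{moment}(ii). If $\psi'$ vanished on a simple root space $\fg_\al$, its orbit would lie in the image of $T^*(G/P_\al)$. That image has dimension at most $2\ell-2$.
\end{proof}

\begin{lem}\label{flat}
The action maps $G\times\ft^*\to\fg^*$ and $B\times\ft^*\to\fn^\perp$ defined by $\kappa$ are flat. In every characteristic, the fiber of $\tg$ over $\psi$ has a single point.
\end{lem}
\begin{proof}
Work over an algebraically closed field. For $u\in U$, the form $u^{-1}\psi$ is nonzero on every simple root space. So it annihilates $w\fn$ only for $w=1$. By the Bruhat decomposition, this gives the second assertion.

It follows that $g\kappa(h)=\psi$ forces $g\in B$ and $h=0$. By Lemma \ref{regular}, the fiber of the first map over $\psi$ has dimension $r$. This map is equivariant for $G$, and for the action of $\mathbb G_m$ on $\fg^*$ by $z^2\on{Ad}^*(2\rho^\vee(z))$, which contracts $\kappa(\ft^*)$ to $\psi$. By semicontinuity, all its fibers have dimension at most $r$. The same bound follows for the second map. Both maps go between smooth varieties whose dimensions differ by $r$, so they are flat. Flatness over $\ZZ$ follows from the fiberwise criterion.
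\end{proof}

By Lemma \ref{flat}, $\kappa^*$ is exact on $G$-equivariant sheaves. So $c_\cF:\kappa^*DS(\cF)\to\HH(\cF)$ is a morphism of cohomological functors. It is an isomorphism for $\cF=\cP(V)$, and hence for all $\cF$.

Every $\HH(\phi)$ is a map of comodules over $H_*^{T^\vee}(\Gr)$. Applied to the maps $\phi:\cP(V)\to\delta[2]$, this shows that $\sigma$ fixes $\kappa$, so $\sigma$ lands in $J$. The module $\kappa^*DS(\cF)$ is generated by the images of the $J$-maps $[\phi,-]:V\otimes R_T\to\kappa^*DS(\cF)$. Hence $c_\cF$ intertwines the coactions, via $\sigma$.

Now let $\cF$ be the dualizing complex of a finite closed union $Z$ of orbits. The coaction on $\HH(\cF)=H_*^{T^\vee}(Z)$ is the coproduct, and we have seen that it factors through $\sigma^*\cO_J$. Applying the counit gives $H_*^{T^\vee}(Z)\subset\sigma^*\cO_J$. So $\sigma$ is a closed embedding. Over the generic point of $\ft^*$, both groups are tori of dimension $r$; for the source this is the localization theorem. Finally, $J$ is flat over $\ft^*$, being a base change of $B\times\ft^*\to\fn^\perp$. So $\sigma$ is an isomorphism. \qed

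\subsection{Proof of Corollary \ref{Cor}}
The last three terms are given by Theorem \ref{Main1}. Identify $\Gr$ with the group of based polynomial loops in a compact form of $G^\vee$. Inversion of loops exchanges $\Gr^\la$ and $\Gr^{-w_0\la}$, and induces the antipode on homology. Together with Verdier duality, it identifies $\HH(i^\la_!)\to\HH(I^\la_!)$ with the $J$-module dual of $\HH(I_*^{-w_0\la})\to\HH(i_*^{-w_0\la})$. Here we use that all these modules are free over $R_T$.

For the last assertion, specialize to $h=0$. By Lemma \ref{flat}, $\tg_\la\to\fg^*$ is finite over a neighborhood of $\psi$, so the direct image commutes with this base change. \qed

\begin{rmk}\label{Kequiv}
Invert the torsion primes of $G^\vee$, so that $\ft^*\to\mathfrak c=\Spec H^*(BG^\vee)$ is faithfully flat. Then $V\mapsto H_\bK(\Gr,\cP(V))$ defines a $G$-torsor on $\mathfrak c$ \cite[Remark 2.5]{YZ}. The construction of $c_\cF$ gives a map $\mathfrak c\to[\fg^*/G]$, and a morphism from the pullback of $DS(\cF)$ to $H_\bK(\Gr,\cF)$. This morphism is an isomorphism, because it becomes $c_\cF$ over $\ft^*$. One recovers in this way the $\bK$-equivariant formulation of \cite{Z}. At a torsion prime that formulation fails already for $\la=0$, since $H^*(BG^\vee,\ZZ)$ has torsion.
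\end{rmk}

\begin{rmk}\label{notsurj}
Suppose that $S^\la\otimes\Sym\fg\to\Gamma(\tg_\la,\cO(\la))$ is onto. By Corollary \ref{Cor}, so is $H^*(\Gr,I^\la_*)\to H^*(\Gr,i^\la_*)$. For $\la$ quasi-minuscule, the costalk of $I^\la_*$ at the base point then embeds in a free abelian group. But Juteau \cite{Ju} showed that this costalk can have torsion at bad primes, for instance in type $E_8$. So \cite[Theorem 1.3]{Z} does not extend to $\ZZ$.
\end{rmk}

\section{Proof of Theorem \ref{Main2}}\label{S4}
\subsection{Proof of (i)}
Nocera \cite{No} constructs a $\La$-linear $E_3$-monoidal structure on $D_\bK(\La)$ and its ind-completion. It extends convolution and induces the structure of \cite{MV} on perverse sheaves. We only use the underlying $E_2$-structure.

Let $\cC$ be the ind-completion of $D^b(\Rep G)$. Its bounded below part is the usual derived category of $G$-modules. The $\cP(V)$ span an ordinary additive category that is closed under convolution. Passing to bounded complexes and killing the acyclic ones, we extend $\cP$ to a continuous $E_2$-monoidal functor $\cC\to\Ind D_\bK(\La)$. The symmetry given by fusion differs from the usual one by a sign. This sign is trivial when the center of $G$ acts trivially on one of the factors, so it plays no role below.

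Let $\cP^R$ be the right adjoint of $\cP$. It is continuous and lax $E_2$-monoidal, so $\cA=\cP^R(\delta)$ is an $E_2$-algebra in $\cC$. The functor $\cP^R$ is conservative, because the $\cP(V)$ generate. It satisfies the projection formula, because the $V$ are dualizable. By the Barr--Beck--Lurie theorem \cite[\S4.7]{Lu}, it induces a monoidal equivalence between $\Ind D_\bK(\La)$ and $\cA$-modules in $\cC$. We pass to compact objects.

The cohomology of $\cP^R(\cF)$ is $\Hom^*(\La,\cP^R(\cF)\otimes\cO_G)=DS(\cF)$. By Theorem \ref{Main1} and universal coefficients, $H^*(\cA)=\Sym\fg$. \qed

\subsection{Proof of (ii)}
We use the principle that a polynomial algebra on even generators has only even $E_2$-cells. It is familiar in homotopy theory (cf. \cite{HW}), and we need an equivariant form of it. Let $\Gamma^j\fg=(\Sym^j\fg^*)^*$.

\begin{prop}\label{formal}
Suppose that $H^3(G,\Sym^j\fg^*)=H^1(G,\fg\otimes\Sym^j\fg^*)=0$ for all $j\ge1$. Then $\cA$ is equivalent to $\sS=\Sym(\fg[-2])$ as an $E_2$-algebra in $\cC$.
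\end{prop}
\begin{proof}
Give $\Sym^j\fg[-2j]$ weight $j$. We construct weight-graded $E_2$-algebras $\La=\sS_0\to\sS_1\to\cdots\to\sS$ such that $\sS_j\to\sS$ is an equivalence in weights $\le j$. Let $Q_j$ be the cofiber of $\sS_{j-1}\to\sS$ in weight $j$. Define $\sS_j$ as the pushout of
\[
\La\leftarrow\on{Free}_{E_2}(Q_j[-1])\to\sS_{j-1}.
\]
Then $\sS=\varinjlim\sS_j$, and $Q_j$ is the weight $j$ part of the derived $E_2$-indecomposables of $\sS$.

These indecomposables are also the reduced twofold bar construction of $\sS$, shifted by $[-2]$; see \cite[\S13]{GKR}. We have $\on{Tor}^{\Sym\fg}(\La,\La)=\wedge\fg$ and $\on{Tor}^{\wedge\fg}(\La,\La)=\Gamma\fg$. So the weight $j$ part of the twofold bar construction is $\Gamma^j\fg$ in degree zero. Hence $Q_j=\Gamma^j\fg[-2]$.

Now forget the weights. The obstruction to extending a map $\sS_{j-1}\to\cA$ to $\sS_j$ lies in $\Hom_\cC(\Gamma^j\fg[-3],\cA)$. Since $H^*(\cA)=\Sym\fg$, this group is built from subquotients of $\Ext^3_G(\Gamma^j\fg,\La)$ and $\Ext^1_G(\Gamma^j\fg,\fg)$. Both vanish by hypothesis. Moreover $\Ext^3_G(\fg,\La)=0$, so we can choose the first map $\fg[-2]\to\cA$ to induce the identity on $H^2$. The resulting algebra map $\sS\to\cA$ is an isomorphism on cohomology. Both objects are bounded below, so it is an equivalence.
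\end{proof}

Let $k$ be a residue field of $\La$, in either of the two cases of (ii). Then $\fg_k\cong\fg_k^*$, and $\Sym^j\fg_k^*$ has a good filtration \cite[II.4.22]{Ja}. So $\fg_k\otimes\Sym^j\fg_k^*$ has one too \cite[II.4.21]{Ja}. Thus neither module has higher cohomology. The cohomology groups over $\La$ are finitely generated, so they vanish as well. Proposition \ref{formal} applies. \qed

\subsection{Proof of (iii)}
Suppose that such an equivalence exists. Compare the endomorphism algebras of the unit objects, and pass to a residue field $k$ of characteristic $p$. We obtain an equivalence of $E_2$-algebras
\[
C^*(Y,k)\simeq R\Gamma(G_k,\Sym(\fg[-2])),\qquad Y=BG^\vee .
\]
An invariant $x\in(\Sym^j\fg_k)^G$, $j\geq1$, gives a map from the formal algebra $k[x]$ to the right side. So we get an $E_2$-map $k[x]\to C^*(Y,k)$. It is compatible with augmentations, because the cells of $k[x]$ lie in degrees $\ge2$.

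Apply the twofold bar construction, compose with its natural map to $C^*(\Omega^2Y,k)$, and dualize. This gives a graded ring homomorphism
\[
\theta_x:H_*(\Omega^2Y,k)\to k[[u]],
\]
where $u$ has homological degree $2j-2$. The constant term of $\theta_x$ is the augmentation. The coefficient of $u$ is the pairing with the double suspension of $x$.

Suppose first that $p$ divides the order of $\pi_1(G^\vee)=\pi_2(Y)$. Then $H^2(Y,k)\neq0$. Since $H^2(G_k,k)=0$, a nonzero class is given by some $x\in\fg_k^G$. For $\ga\in\pi_2(Y)=\pi_0(\Omega^2Y)$ we have $\theta_x(\ga)=1+\langle x,\ga\rangle u+\cdots$. But $\ga$ has finite order and $1+uk[[u]]$ is torsion free. So $\langle x,\ga\rangle=0$ for all $\ga$, a contradiction. This settles the classical types, and also $(E_6,3)$ and $(E_7,2)$.

In the remaining cases $p\nmid|\pi_1(G^\vee)|$ and $H^4(Y,k)=k$. This space is spanned by the reduction $x$ of a primitive integral invariant in $\Sym^2\fg$. Let $K_0$ be the simply connected compact form of $G^\vee$, and $t_2$ a generator of $H_2(\Omega K_0,k)$. Then $\theta_x(t_2)$ is a nonzero multiple of $u$, so $t_2$ is not nilpotent in the Pontryagin ring.

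However, $t_2^p=0$ for $(G_2,2)$ by \cite{Bo}, for $(F_4,3)$ by \cite{Wa}, and for $(E_8,5)$ by \cite{HHK}. The inclusions $G_2\subset F_4\subset E_6\subset E_7\subset E_8$ are isomorphisms on $\pi_3$. So $t_2^p=0$ in all the remaining cases, which is a contradiction. \qed

\begin{rmk}\label{spin}
If the center may be disconnected, then \eqref{derived} can fail over $\ZZ$ even as a triangulated equivalence matching the unit objects. Such an equivalence would identify $H^*(BG^\vee,\ZZ)$ modulo torsion with $(\Sym\fg)^G$, which is a normal domain. The former ring is a subring of $R_T^W$ with the same fraction field, and $R_T^W$ is integral over it. So it is normal only if it equals $R_T^W$. Feshbach \cite{Fe} showed that this is not so for $\on{Spin}(12)$. Totaro \cite{To} found a closely related discrepancy between the de Rham and singular cohomology of classifying spaces.
\end{rmk}

\end{document}
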